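\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1.} }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{Phragm\'en-Lindel\"of theorems and $p$-harmonic measures for pairs of disjoint domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two non-negative $p$-subharmonic functions $u,v$ with $uv=0$ in the unit ball of $\R^n$ satisfy $u(x)v(y)\le c\,|x-y|^2\sup u\,\sup v$ in the ball of half the radius, for all $n\ge2$ and $p\in(1,\infty]$. For finite $p$, this leads to a counterpart of the Alt--Caffarelli--Friedman monotonicity theorem, including the case of equality, and to the Friedland--Hayman inequality for the $p$-Laplacian. We also obtain Beurling's inequality for the $p$-harmonic measures of two arbitrary disjoint domains, and a Phragm\'en-Lindel\"of theorem for such pairs in which both the exponent and the constant are sharp.
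\end{abstract}

\section{Introduction}

This paper concerns the growth of subsolutions to the $p$-Laplace equation
\begin{align}\label{eq:plap}
\Delta_p u:=\nabla\cdot(|\nabla u|^{p-2}\nabla u)=0,\qquad p\in(1,\infty),
\end{align}
in $\R^n$, $n\ge2$, and to its limiting form $\Delta_\infty u:=\langle D^2u\,\nabla u,\nabla u\rangle=0$. Such subsolutions are called $p$-subharmonic; precise definitions are given in Section \ref{sec:prel}. Their growth in an unbounded domain is tied to the decay of the following quantity, see Heinonen--Kilpel\"ainen--Martio \cite[Chapter 11]{HKM}.

\begin{definition}\label{def:measure}
Given $p\in(1,\infty)$, a bounded domain $G$ and a set $E\subset\partial G$, consider all non-negative $p$-superharmonic functions in $G$ whose lower limit at each point of $E$ is at least $1$. Their pointwise infimum is the $p$-harmonic measure of $E$ with respect to $G$.
\end{definition}

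Lundstr\"om \cite{Lu16} estimated this measure when the boundary stays close to an $m$-dimensional hyperplane and $p>n-m$. He deduced that a $p$-subharmonic function in a domain omitting the hyperplane, with non-positive boundary values, is either non-positive or grows at least like $R^{(p-n+m)/(p-1)}$. For $m=n-1$ this is the linear growth in the theorem of Phragm\'en--Lindel\"of \cite{PL08}. If the hyperplane is replaced by an arbitrary set which separates space, linear growth may fail on one side, as it does in a wide cone. For the Laplacian it is a fundamental fact that the loss on one side is always made up for on the other. We prove that this remains true for every $p$ and in every dimension.

Let $u$ and $v$ be non-negative $p$-subharmonic functions in the ball $B_R=B(w,R)$ with $uv=0$, and write $M_u(r)=\sup_{B_r}u$. Nothing is assumed about the sets where $u$ and $v$ are positive. Our main estimate, Theorem \ref{th:main}, gives
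\begin{align}\label{eq:intro-main}
u(x)\,v(y)\le 900\Big(1+\frac{n-1}{p-1}\Big)\,\frac{|x-y|^2}{R^2}\,M_u(R)\,M_v(R),
\qquad x,y\in B_{R/2}.
\end{align}
The functions $(x_n)_+$ and $(x_n)_-$ show that the exponent $2$ cannot be improved. For finite $p$, we deduce in Theorem \ref{th:mono} that
\begin{align}\label{eq:intro-acf}
\frac1{r^{2n}}\int_{B_r}|\nabla u|^p\,dx\int_{B_r}|\nabla v|^p\,dx
\le\frac{c(n,p)}{R^{2n}}\int_{B_R}|\nabla u|^p\,dx\int_{B_R}|\nabla v|^p\,dx
\end{align}
whenever $0<r<R$. Behind \eqref{eq:intro-acf} is a non-decreasing functional $J(r)$. We show that $J$ is a positive constant only if $u$ and $v$ are linear on the two sides of a hyperplane, and that it is nearly constant only if they are close to such a pair (Theorem \ref{th:stab}). For homogeneous functions of degrees $\rho_1$ and $\rho_2$ we get
\begin{align}\label{eq:intro-fh}
\sqrt{\rho_1}+\sqrt{\rho_2}\ge2,\qquad\text{and hence}\qquad\rho_1+\rho_2\ge2,
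\end{align}
with equality in the last inequality only for half-spaces (Corollary \ref{cor:FH}).

We then return to $p$-harmonic measure. Theorem \ref{th:measure} shows that if $G_1,G_2\subset B_R$ are disjoint domains and $\omega_i$ is the $p$-harmonic measure of $\partial G_i\cap\partial B_R$ with respect to $G_i$, then $\omega_1(x)\omega_2(y)\le c|x-y|^2/R^2$ for $x,y\in B_{R/2}$. Theorem \ref{th:PL} is the corresponding result of Phragm\'en-Lindel\"of type. If $u$ and $v$ are as above in all of $\R^n$, and neither vanishes identically, then
\begin{align}\label{eq:intro-pl}
L=\lim_{R\to\infty}\frac{M_u(R)M_v(R)}{R^2}\ \text{ exists in }(0,\infty],
\quad\text{and}\quad u(x)v(y)\le\frac L4\,|x-y|^2.
\end{align}
Equality at a single pair of distinct points forces $u$ and $v$ to be linear in complementary half-spaces.

For $p=2$, estimates of this kind have a long history. In the plane they go back to the work of Ahlfors \cite{A30} and Carleman \cite{C33} on Denjoy's conjecture, and to Beurling \cite{B33}. In higher dimensions, the inequality $\rho_1+\rho_2\ge2$ is due to Friedland--Hayman \cite{FH76}. It is the core of the monotonicity formula of Alt--Caffarelli--Friedman \cite{ACF84}, on which much of the theory of two-phase free boundary problems rests, see Caffarelli--Salsa \cite{CS05}. For applications to harmonic measure see Bishop--Carleson--Garnett--Jones \cite{BCGJ89} and Kenig--Preiss--Toro \cite{KPT09}, and for sharp stability see Allen--Kriventsov--Neumayer \cite{AKN23}.

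For $p\ne2$, sharp growth rates are known in particular geometries. Besides \cite{Lu16}, we mention Lindqvist \cite{L85} for the complement of a hyperplane when $p=n$, and Krol' \cite{K73} and Lundstr\"om--Singh \cite{LS23} for planar sectors. Two solutions in the \emph{same} domain can be compared by the boundary Harnack inequality, recently proved in uniform domains by Hara \cite{H26}. For solutions in disjoint domains, the lack of an Alt--Caffarelli--Friedman formula is a well known obstacle. Dipierro--Karakhanyan \cite{DK18a,DK18b} and De Silva--Savin \cite{DS19} found ways around it for certain two-phase problems, by making use of the free boundary condition. As far as we know, none of \eqref{eq:intro-main}--\eqref{eq:intro-pl} was available for finite $p\neq2$ and $n\ge3$. (For $p=\infty$ each function is locally Lipschitz, and \eqref{eq:intro-main} is elementary.) We point out that the energy in \eqref{eq:intro-acf} is only shown to be monotone up to a constant factor, and that our stability theorem, unlike that of \cite{AKN23}, gives no rate.

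The linear proofs use integration over spheres and symmetrization. We use neither, and instead apply the maximum principle to the function $\sqrt{u(x)v(y)}$ of $2n$ variables. Where this function is touched from above by a function of $|x-y|$, the gradients of $\log u$ and $\log v$ are opposite vectors. If $x$ and $y$ are then moved as mirror images of each other, $u$ and $v$ change at the same relative rate, and so the concavity of the geometric mean costs nothing. Doubling the variables in this way is the method of Ishii--Lions \cite{IL90}, and the mirror motion is the reflection coupling of Lindvall--Rogers \cite{LR86}. Related arguments were used for $p$-harmonic functions by Luiro--Parviainen--Saksman \cite{LPS13}, and for logarithms of eigenfunctions by Andrews--Clutterbuck \cite{AC11}. What we add is the application to a product of two different functions. In the case of equality we adapt Bony's propagation of maxima \cite{Bo69}.

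\section{Notation and preliminary lemmas}\label{sec:prel}

We write $B(w,r)$ for an open ball, $|E|$ for Lebesgue measure and $t_\pm=\max\{\pm t,0\}$. When the center $w$ is understood, $B_r=B(w,r)$ and $M_u(r)=\sup_{B_r}u$. The letter $c$ stands for a positive constant which may change from line to line and depends only on $n$ and $p$, unless other parameters are listed. We put
\[
\lambda=\frac1{p-1},\qquad\kappa=(n-1)\lambda,
\]
with $\lambda=\kappa=0$ if $p=\infty$.

For finite $p$, a $p$-harmonic function is a continuous weak solution of \eqref{eq:plap}. An upper semicontinuous function $u$ in an open set $G$, not identically $-\infty$ in any component, is \emph{$p$-subharmonic} if the following holds for every open $D\Subset G$: whenever $h\in C(\overline D)$ is $p$-harmonic in $D$ and $u\le h$ on $\partial D$, we have $u\le h$ in $D$. For $p=\infty$ the term means a viscosity subsolution of $\Delta_\infty u=0$. The negative of a $p$-subharmonic function is \emph{$p$-superharmonic}.

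For $q\in\R^n\setminus\{0\}$ and a symmetric matrix $X$, let
\begin{align}\label{eq:F}
F(q,X)=\langle X\xi_n,\xi_n\rangle+\lambda\sum_{i<n}\langle X\xi_i,\xi_i\rangle,
\end{align}
where $\xi_1,\dots,\xi_n$ is any orthonormal basis with $\xi_n=q/|q|$. Thus, for finite $p$, $\Delta_p\phi=(p-1)|\nabla\phi|^{p-2}F(\nabla\phi,D^2\phi)$ wherever $\nabla\phi\neq0$.

\begin{lemma}\label{le:visc}
Let $p\in(1,\infty]$. A real-valued upper semicontinuous function $u$ is $p$-subharmonic if and only if $F(\nabla\phi(x),D^2\phi(x))\ge0$ whenever $\phi\in C^2$, $u-\phi$ has a local maximum at $x$, and $\nabla\phi(x)\ne0$.
\end{lemma}
\pf For $p=\infty$ this is the definition. For finite $p$ it is the theorem of Juutinen--Lindqvist--Manfredi \cite{JLM01}. \done

In particular, the maximum of a $p$-subharmonic function and a constant is $p$-subharmonic. Moreover, if $u$ is $p$-subharmonic in $G$ and $\limsup_{x\to y}u(x)\le0$ for all $y\in\partial G$, then $u_+$, extended by zero, is $p$-subharmonic in $\R^n$. Indeed, a test function at a zero of the extension has vanishing gradient. The same remark applies locally.

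For an upper semicontinuous function $f$, let $\overline J^{2,+}f(x)$ be the set of limits of $(\nabla\phi_j(x_j),D^2\phi_j(x_j))$, where $\phi_j\in C^2$, $f-\phi_j$ has a local maximum at $x_j$, and $(x_j,f(x_j))\to(x,f(x))$.

\begin{lemma}\label{le:sums}
(Theorem on sums) Let $f_1,f_2$ be real-valued and upper semicontinuous, let $\phi\in C^2$, and suppose that $f_1(x)+f_2(y)-\phi(x,y)$ has a local maximum at $(x_0,y_0)$. For every $\eps>0$ there are symmetric matrices $X,Y$ such that, with the derivatives of $\phi$ taken at $(x_0,y_0)$,
\[
(\nabla_x\phi,X)\in\overline J^{2,+}f_1(x_0),\quad
(\nabla_y\phi,Y)\in\overline J^{2,+}f_2(y_0),\quad
\begin{pmatrix}X&0\\0&Y\end{pmatrix}\le D^2\phi+\eps I.
\]
\end{lemma}
\pf See Crandall--Ishii--Lions \cite[Theorem 3.2]{CIL92}. \done

\begin{lemma}\label{le:local}
Let $p\in(1,\infty)$ and let $u\ge0$ be $p$-subharmonic in $B_{2r}$. Then $u\in W^{1,p}_{loc}(B_{2r})$ is a weak subsolution of \eqref{eq:plap}, and for every $q>0$,
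\[
\int_{B_r}|\nabla u|^p\,dx\le c\,r^{n-p}M_u(2r)^p,\qquad
M_u(r)\le c(n,p,q)\Big(r^{-n}\int_{B_{2r}}u^q\,dx\Big)^{1/q}.
\]
\end{lemma}
\pf By \cite[Corollary 7.20 and Theorem 7.22]{HKM}, $u$ is a weak subsolution, and its supremum over an open set equals its essential supremum. The two inequalities are the Caccioppoli estimate and the local maximum estimate of \cite[Chapter 3]{HKM}. \done

\begin{lemma}\label{le:compact}
(Compactness) Let $p\in(1,\infty)$ and let $u_k\ge0$ be $p$-subharmonic in $B(0,k)$ and locally uniformly bounded. There is a $p$-subharmonic function $u\geq0$ in $\R^n$ such that, along a subsequence,
\begin{itemize}
\item[(i)] $\limsup u_k(x_k)\le u(x)$ whenever $x_k\to x$;
\item[(ii)] for every $x$ there are $x_k\to x$ with $u_k(x_k)\to u(x)$;
\item[(iii)] $u_k\to u$ in $L^p_{loc}(\R^n)$.
\end{itemize}
\end{lemma}
\pf The compactness theorem for $\Gamma$-convergence \cite[Theorem 8.5]{DM93}, applied to $-u_k$, gives an upper semicontinuous $u$ satisfying (i) and (ii). If $u-\phi$ has a strict local maximum at $x$, then by (i) and (ii) the functions $u_k-\phi$ have local maxima at points tending to $x$. Hence $u$ is $p$-subharmonic, by Lemma \ref{le:visc}.

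By Lemma \ref{le:local} and Rellich's theorem, we may assume that $u_k\to\tilde u$ in $L^p_{loc}$ and almost everywhere. By (i), $\tilde u\le u$ almost everywhere. Let $x$ be an $L^p$-Lebesgue point of $\tilde u$. Applying Lemma \ref{le:local} to $(u_k-\tilde u(x))_+$ and using (ii), we find
\[
u(x)-\tilde u(x)\le c\Big(r^{-n}\int_{B(x,2r)}|\tilde u(y)-\tilde u(x)|^p\,dy\Big)^{1/p}\to0\quad\text{as }r\to0.
\]
This proves (iii). \done

\section{Estimates for products of $p$-subharmonic functions}\label{sec:main}

In this section we first derive a differential inequality for products in $2n$ variables, and then construct a barrier for it. The two together give the main estimate, Theorem \ref{th:main}.

We call $(u,v)$ an \emph{admissible pair} in an open set $G$ if $u$ and $v$ are non-negative and $p$-subharmonic in $G$ and $uv=0$ in $G$. The basic examples are the \emph{two-plane pairs}
\begin{align}\label{eq:twoplane}
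u(x)=\alpha\langle x-x_0,\nu\rangle_+,\qquad v(x)=\beta\langle x-x_0,\nu\rangle_-,\qquad\alpha,\beta>0,\quad|\nu|=1.
\end{align}
For a pair of points $(x,y)$ we use throughout the notation
\[
\ell=|x-y|,\qquad z=\frac{x+y}2,\qquad e=\frac{x-y}{\ell}\quad(\text{if }x\ne y).
\]
If $\Psi$ is a function of $(x,y)$, then $D^2\Psi[\xi,\eta]$ denotes the second derivative of $t\mapsto\Psi(x+t\xi,y+t\eta)$ at $t=0$. For example,
\begin{align}\label{eq:D2l}
D^2\ell[\xi,\eta]=|(\xi-\eta)^\perp|^2/\ell,
\end{align}
where $\perp$ denotes the component orthogonal to $e$.

\begin{lemma}\label{le:twopoint}
Let $p\in(1,\infty]$, let $u,v\ge0$ be $p$-subharmonic, let $a,b>0$, and put $W(x,y)=u(x)^{1/a}v(y)^{1/b}$. Suppose that $\Psi>0$ is $C^2$ and that $W/\Psi$ has a positive local maximum at a point where $P=|\nabla_x\Psi|$ and $Q=|\nabla_y\Psi|$ are non-zero. Let $(\xi_i)$ and $(\eta_i)$ be orthonormal bases of $\R^n$ with $\xi_n=\nabla_x\Psi/P$ and $\eta_n=\nabla_y\Psi/Q$. Then, at that point,
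\begin{align}\label{eq:twopoint}
D^2\Psi[\xi_n,\eta_n]+\lambda\sum_{i<n}D^2\Psi[\xi_i,\eta_i]+\frac{aP^2+bQ^2-(P+Q)^2}{\Psi}\ge0.
\end{align}
\end{lemma}
\pf Call the point $(x_0,y_0)$. Replace $u$ by $\max\{u,u(x_0)/2\}$ and $v$ by $\max\{v,v(y_0)/2\}$. The local maximum persists: by upper semicontinuity, at nearby points where one of the functions has been changed, the new $W$ is at most a fixed fraction of $W(x_0,y_0)$. Thus $f_1=a^{-1}\log u$ and $f_2=b^{-1}\log v$ are real-valued, and $f_1(x)+f_2(y)-\log\Psi$ has a local maximum at $(x_0,y_0)$.

If $\phi$ touches $f_1$ from above, then $\exp(a\phi)$ touches $u$ from above, and its Hessian is a positive multiple of $D^2\phi+a\nabla\phi\otimes\nabla\phi$. By Lemma \ref{le:visc} and the continuity of $F$,
\[
F(q,X)+a|q|^2\ge0\qquad\text{for }(q,X)\in\overline J^{2,+}f_1(x_0),\ q\ne0.
\]
The same holds for $f_2$, with $b$ in place of $a$. We apply Lemma \ref{le:sums} with $\phi=\log\Psi$, add the two inequalities, and evaluate $F$ in the bases $(\xi_i)$ and $(\eta_i)$. Letting $\eps\to0$ gives
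\[
D^2(\log\Psi)[\xi_n,\eta_n]+\lambda\sum_{i<n}D^2(\log\Psi)[\xi_i,\eta_i]+\frac{aP^2+bQ^2}{\Psi^2}\ge0.
\]
The first derivative of $\Psi$ in the direction $(\xi_i,\eta_i)$ is $0$ for $i<n$ and $P+Q$ for $i=n$. Since $D^2\log\Psi=\Psi^{-1}D^2\Psi-\Psi^{-2}\nabla\Psi\otimes\nabla\Psi$, we obtain \eqref{eq:twopoint}. \done

When $a+b=4$, the function $\Psi=\ell$ gives equality in \eqref{eq:twopoint}, for every $p$ and $n$. The next lemma perturbs it into a strict barrier. For the rest of the paper we fix
\[
K=4\sqrt{1+\kappa},\qquad\delta=\frac1{4K}.
\]

\begin{lemma}\label{le:barrier}
Let $p$ and $W$ be as in Lemma \ref{le:twopoint}, with $a+b=4$. Let $0<\eps\le1$ and $\tau>0$, and put
\[
d=1-\eps|z|^2,\qquad s=\frac\ell d,\qquad g(s)=s-\eps Ks^2.
\]
Then $W/(g(s)+\tau)$ has no positive local maximum at a point where $|z|<1$ and $0<s<\delta$.
\end{lemma}
\pf Put $\Psi=g(s)+\tau$. We show that \eqref{eq:twopoint} fails at every such point. There we have
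\begin{align}\label{eq:g}
0<d\le1,\qquad\tfrac12\le g'\le1,\qquad g''=-2\eps K,\qquad g(s)\ge(1-\eps/4)s.
\end{align}
With $m=-\eps sz$, so that $|m|\le\eps s\le1/16$, differentiation gives
\[
\nabla_xs=\frac{e-m}d,\qquad\nabla_ys=-\frac{e+m}d.
\]
Hence $\xi_n=(e-m)/|e-m|$ and $\eta_n=-(e+m)/|e+m|$, and both $|\xi_n-e|$ and $|\eta_n+e|$ are at most $2|m|$. Let $O$ be the rotation which takes $\xi_n$ to $-\eta_n$ and fixes all vectors orthogonal to both. Then $\|O-I\|=|\xi_n+\eta_n|\le4|m|$. Complete $\xi_n$ to an orthonormal basis and put $\eta_i=O\xi_i$ for $i<n$. With this choice,
\[
|(\xi_i-\eta_i)^\perp|\le4|m|\qquad\text{for }i=1,\dots,n.
\]

Fix $i$, and let dots denote derivatives in the direction $(\xi_i,\eta_i)$. By \eqref{eq:D2l}, $\ddot\ell\le16|m|^2/\ell\le16\eps s/d$. Also $|\dot d|\le2\eps$ and $|\ddot d|\le2\eps$. Differentiating $\ell=sd$ twice, we get
\[
\ddot s=\frac{\ddot\ell-2\dot s\dot d-s\ddot d}{d}\le\frac{\eps}{d^2}\big(18s+4d|\dot s|\big).
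\]
If $i<n$, then $\dot s=0$. If $i=n$, then $d\dot s=|e-m|+|e+m|\in[2,5/2]$. Since $D^2\Psi[\xi_i,\eta_i]=g''\dot s^2+g'\ddot s$, it follows from \eqref{eq:g} that
\begin{align}\label{eq:second}
D^2\Psi[\xi_n,\eta_n]\le\frac{\eps}{d^2}(-8K+15),\qquad
D^2\Psi[\xi_i,\eta_i]\le\frac{18\,\eps s}{d^2}\quad(i<n).
\end{align}
Next, $P=g'|e-m|/d$ and $Q=g'|e+m|/d$. As $a+b=4$,
\[
aP^2+bQ^2-(P+Q)^2\le\frac{(g')^2}{d^2}\big(4(1+|m|)^2-4\big)\le\frac{9\,\eps s}{d^2}.
\]
Since $\Psi\ge3s/4$, the last term in \eqref{eq:twopoint} is at most $12\eps/d^2$. Together with \eqref{eq:second}, this bounds the left side of \eqref{eq:twopoint} by
\[
\frac\eps{d^2}\big(-8K+27+18\kappa\delta\big)\le\frac{\eps\sqrt{1+\kappa}}{d^2}\Big(-32+27+\frac98\Big)<0.
\]
The lemma now follows from Lemma \ref{le:twopoint}. \done

We can now state the main estimate. The case $a=b=2$ is \eqref{eq:intro-main}.

\begin{theorem}\label{th:main}
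Let $p\in(1,\infty]$ and let $(u,v)$ be an admissible pair in $B(w,R)$ with $0\le u,v\le1$. If $a,b>0$ and $a+b=4$, then
\begin{align}\label{eq:main}
u(x)^{1/a}\,v(y)^{1/b}\le C_0\,\frac{|x-y|}R,\qquad C_0=30\sqrt{1+\kappa},
\end{align}
whenever $x,y\in B(w,R/2)$.
\end{theorem}

Before the proof we record two consequences. The first is a reformulation which eliminates $a$ and $b$.

\begin{corollary}\label{cor:sqrt}
Let $u,v$ be as in Theorem \ref{th:main}. If $x,y\in B(w,R/2)$, $u(x)v(y)>0$ and $C_0|x-y|\le R$, then
\[
\sqrt{\log\frac1{u(x)}}+\sqrt{\log\frac1{v(y)}}\ge2\sqrt{\log\frac R{C_0|x-y|}}.
\]
\end{corollary}
\pf Take logarithms in \eqref{eq:main}, and note that for $U,V\ge0$ the infimum of $U/a+V/b$ over $a+b=4$ is $(\sqrt U+\sqrt V)^2/4$. \done

The second is the Lipschitz continuity of solutions to two-phase free boundary problems, obtained by the argument of \cite{ACF84}. Its hypothesis says only that a steep slope on one side forces a definite slope on the other. This is what a free boundary condition $h^+_\nu=G(h^-_\nu)$ expresses, for any increasing $G$ tending to infinity. In \cite{DS19}, $G(t)$ is assumed to behave like $t$ for large $t$.

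\begin{corollary}\label{cor:lip}
Let $p\in(1,\infty)$ and $A\ge1$. Let $h\in C(B(0,1))$, $|h|\le1$, be $p$-harmonic in $\{h\ne0\}$. Assume the following for both $f=h$ and $f=-h$. If a ball contained in $\{f>0\}$ has a zero $x_0\in B(0,1)$ of $f$ on its boundary, and $\nu$ is its inner unit normal at $x_0$, then
\[
\liminf_{t\downarrow0}\frac{f(x_0+t\nu)}t\ge A\quad\text{implies}\quad\limsup_{t\downarrow0}\frac{-f(x_0-t\nu)}t\ge1.
\]
Then $h$ is Lipschitz continuous in $B(0,1/2)$, with constant $cA$.
\end{corollary}
\pf The pair $(h_+,h_-)$ is admissible. Let $x\in B(0,1/2)$ with, say, $h(x)>0$, and let $r$ be the smaller of $1/8$ and the distance from $x$ to $\{h=0\}$. We claim that $h(x)\le cAr$. This is clear if $r=1/8$. Otherwise, let $x_0\in\partial B(x,r)$ be a zero of $h$. Harnack's inequality, and comparison with a radial solution in $B(x,r)\setminus\overline{B(x,r/2)}$, give
\[
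\alpha:=\liminf_{t\downarrow0}h(x_0+t\nu)/t\ge h(x)/(cr).
\]
If $\alpha\ge A$, then the hypothesis and Theorem \ref{th:main}, applied in $B(x_0,3/8)$ to the points $x_0\pm t\nu$, give $\alpha\le c$. So $\alpha\le cA$ in either case, which proves the claim. The interior gradient estimate \cite{Le83} and Harnack's inequality now give $|\nabla h(x)|\le ch(x)/r\le cA$. As $h$ is continuous, the corollary follows. \done

\pfof{Theorem \ref{th:main}}
By passing to a slightly smaller ball and rescaling, we may assume that $w=0$, $R=1$, and that the hypotheses hold in a neighborhood of $\overline{B(0,1)}$. We use Lemma \ref{le:barrier} with $\eps=1$, on the compact set
\[
\mathcal D=\{(x,y):|z|\le1,\ \ell\le\delta(1-|z|^2)\}.
\]
On $\mathcal D$ we have $|x|,|y|\le|z|+\delta(1-|z|)\le1$, so $W=u(x)^{1/a}v(y)^{1/b}$ is defined there.

Fix $\tau>0$. Let $T=W/(g(s)+\tau)$ off the diagonal and $T=0$ on the diagonal. The function $W$ is upper semicontinuous and vanishes on the diagonal, and $0\le T\le W/\tau$. Hence $T$ is upper semicontinuous on $\mathcal D$ and attains its maximum. If the maximum is positive, then it is attained off the diagonal, where $|z|<1$. By Lemma \ref{le:barrier}, $s=\delta$ at that point. Therefore $T\le1/g(\delta)=4/(3\delta)$ on $\mathcal D$. Letting $\tau\to0$, we obtain
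\[
W\le\frac4{3\delta}\,s
\]
whenever $|z|<1$ and $s\le\delta$. For $s>\delta$ the same inequality holds because $W\le1$. Finally, if $x,y\in B(0,1/2)$, then $s\le4\ell/3$, and $16/(9\delta)\le C_0$. \done

\section{A monotonicity theorem of Alt--Caffarelli--Friedman type}\label{sec:mono}

Throughout this section $p\in(1,\infty)$. For an admissible pair in $B_R=B(w,R)$ and $0<r\le R$, we consider the three quantities
\begin{gather*}
J(r)=\sup_{\substack{x,y\in B_r\\x\ne y}}\frac{4\,u(x)\,v(y)}{|x-y|^2},\qquad
\Pi(r)=\frac{M_u(r)\,M_v(r)}{r^2},\\
\Phi(r)=\frac1{r^{2n}}\int_{B_r}|\nabla u|^p\,dx\int_{B_r}|\nabla v|^p\,dx.
\end{gather*}
For a two-plane pair \eqref{eq:twoplane} with $x_0=w$, we have $J=\Pi=\alpha\beta$. The functional $J$ is non-decreasing by its definition. The content of the following theorems is that it is finite, that it is equivalent to $\Pi$ and $\Phi^{1/p}$, and that it must increase unless the pair is a two-plane pair.

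\begin{theorem}\label{th:mono}
Let $(u,v)$ be a bounded admissible pair in $B(w,R)$.
\begin{itemize}
\item[(a)] We have $\Pi(r)\le J(r)\le c\,\Pi(2r)$ if $2r\le R$, and
\[
c^{-1}\Phi(r/2)^{1/p}\le J(r)\le c\,\Phi(4r)^{1/p}\qquad\text{if }4r<R.
\]
Consequently, $\Pi(r)\le c\,\Pi(t)$ and $\Phi(r)\le c\,\Phi(t)$ whenever $0<r\le t\le R$.
\item[(b)] $J$ is equal to a positive constant on $(0,R)$ if and only if $(u,v)$ is a two-plane pair in $B(w,R)$ whose hyperplane passes through $w$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th:stab}
For every $\eps>0$ there is $\sigma=\sigma(n,p,\eps)\in(0,1/4)$ with the following property. Let $(u,v)$ be a bounded admissible pair in $B(w,r/\sigma)$ such that
\[
J(\sigma r)\ge(1-\sigma)J(r/\sigma)>0.
\]
Then $\Pi(r)\ge(1-\eps)J(r)$, and for some unit vector $\nu$,
\begin{align}\label{eq:close}
\frac1{|B_r|}\int_{B_r}\Big|\frac{u(x)}{M_u(r)}-\frac{\langle x-w,\nu\rangle_+}r\Big|+\Big|\frac{v(x)}{M_v(r)}-\frac{\langle x-w,\nu\rangle_-}r\Big|\,dx\le\eps.
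\end{align}
\end{theorem}

\begin{remark}
Part (b) of Theorem \ref{th:mono} fails for $p=\infty$. If $|w|=1$, then $u=(|x|-1)_+$ and $v=(1-|x|)_+$ form an admissible pair in $B(w,1/2)$ with $J\equiv1$.
\end{remark}

We derive two corollaries before giving the proofs.

\begin{corollary}\label{cor:FH}
(Friedland--Hayman inequality) Let $(u,v)$ be an admissible pair in $\R^n$, where $u$ and $v$ are not identically zero and are positively homogeneous of degrees $\rho_1,\rho_2>0$. Then \eqref{eq:intro-fh} holds, and $\rho_1+\rho_2=2$ only if $(u,v)$ is a two-plane pair.
\end{corollary}
\pf Fix $x,y$ with $u(x)v(y)>0$. Apply Corollary \ref{cor:sqrt} to $u/M_u(R)$ and $v/M_v(R)$ in $B(0,R)$, divide by $\sqrt{\log R}$, and let $R\to\infty$. This gives the first inequality in \eqref{eq:intro-fh}, and the second follows by the Cauchy--Schwarz inequality. If $\rho_1+\rho_2=2$, then $J$ is constant by scaling, and Theorem \ref{th:mono} applies. \done

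The second corollary shows that a fixed factor is gained at each scale where the configuration is not flat. For disjoint measurable sets $\Omega_1,\Omega_2$, and with $H_\nu=\{x:\langle x-w,\nu\rangle>0\}$, put
\[
\mathcal E(t)=\inf_{|\nu|=1}\frac{|(B_t\cap H_\nu)\setminus\Omega_1|+|(B_t\cap H_{-\nu})\setminus\Omega_2|}{|B_t|}.
\]
For $\eps_0>0$, let $N_{\eps_0}(r,R)$ be the measure of $\{t\in(r,R):\mathcal E(t)\ge\eps_0\}$ with respect to $dt/t$.

\begin{corollary}\label{cor:gain}
Let $(u,v)$ be a bounded admissible pair in $B(w,R)$, with $u=0$ outside $\Omega_1$ and $v=0$ outside $\Omega_2$. For every $\eps_0>0$ there is $\gamma=\gamma(n,p,\eps_0)>0$ such that
\[
\Pi(r)\le c(n,p,\eps_0)\exp\big(-\gamma N_{\eps_0}(r,R)\big)\,\Pi(R),\qquad0<r<R.
\]
\end{corollary}
\pf Treating the slab $|\langle x-w,\nu\rangle|<\sqrt\eps\,r$ separately, and using Chebyshev's inequality outside it, we see that
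\begin{align}\label{eq:flat}
\text{\eqref{eq:close} implies }\ \mathcal E(r)\le c\sqrt\eps.
\end{align}
Fix $\eps$ with $c\sqrt\eps<\eps_0$, and take $\sigma$ from Theorem \ref{th:stab}. By Theorem \ref{th:mono}(a) we may assume that $r<\sigma^2R/2$ and $J(r)>0$. For $t\in(r/\sigma,\sigma R/2)$, the difference $\log J(t/\sigma)-\log J(\sigma t)$ is non-negative, and it is at least $\sigma$ if $\mathcal E(t)\ge\eps_0$. Integrating with respect to $dt/t$ and using the monotonicity of $J$, we get
\[
\sigma N_{\eps_0}(r/\sigma,\sigma R/2)\le2\log\frac1\sigma\,\log\frac{J(R/2)}{J(r)}.
\]
The omitted values of $t$ contribute at most $\log(2/\sigma^2)$ to $N_{\eps_0}(r,R)$. Theorem \ref{th:mono}(a) completes the proof. \done

The proofs of the theorems depend on two lemmas, in which
\[
W(x,y)=2\sqrt{u(x)v(y)}.
\]
Lemmas \ref{le:twopoint} and \ref{le:barrier} apply to this function with $a=b=2$, and then the last term of \eqref{eq:twopoint} is $(P-Q)^2/\Psi$. The first lemma is a strong maximum principle.

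\begin{lemma}\label{le:rigid}
Let $G$ be a ball or $\R^n$, and let $(u,v)$ be an admissible pair in $G$ with $W\le\ell$ in $G\times G$. Suppose that $W=\ell$ at a pair $(x_0,y_0)$ with $x_0\neq y_0$. Let $x\mapsto x^*$ be the reflection which exchanges $x_0$ and $y_0$. Then $(u,v)$ is a two-plane pair in $G\cap G^*$, with $\alpha\beta=1$, and its hyperplane is the mirror of the reflection.
\end{lemma}
\pf Place the origin at $(x_0+y_0)/2$, and let $\nu=(x_0-y_0)/|x_0-y_0|$. Put
\[
H=\{x\in G\cap G^*:\langle x,\nu\rangle>0\},\qquad Z=\{x\in H:W(x,x^*)=|x-x^*|\}.
\]
The set $H$ is open and convex. The set $Z$ contains $x_0$ and is relatively closed in $H$, by upper semicontinuity.

\emph{Step 1: $Z=H$.} Suppose not. Then there are $x_2\in H$ and $t>0$ such that $\overline{B(x_2,2t)}\subset H$, the ball $B(x_2,t)$ does not meet $Z$, and its boundary contains a point $x_1\in Z$. Let
\[
\phi(x)=\exp(-N|x-x_2|^2)-\exp(-Nt^2).
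\]
For $|x-x_2|\ge t/2$ and any $q\neq0$,
\[
F(q,D^2\phi(x))\ge\exp(-N|x-x_2|^2)\big(N^2t^2\min\{1,\lambda\}-2N(1+\kappa)\big).
\]
As $\lambda>0$, we can fix $N$ so that $F(q,D^2\phi)\ge c_1>0$ for $t/2\le|x-x_2|\le2t$. Consider the compact set
\[
\mathcal R=\{(x,y):t/2\le|x-x_2|\le2t,\ |y-x^*|\le t'\}.
\]
We take $t'>0$ so small that $\mathcal R\subset G\times G$, that $\mathcal R$ does not meet the diagonal, and that $W<\ell$ on the part of $\mathcal R$ where $|x-x_2|=t/2$. The last requirement can be met by upper semicontinuity and compactness.

The function
\[
\vartheta(x,y)=|e-\nu|^2+\langle z,e\rangle^2
\]
is smooth near $\mathcal R$ and vanishes in $\mathcal R$ exactly where $y=x^*$. Fix $N'$ so large that $\psi=\phi(x)-N'\vartheta$ is non-positive on the part of $\mathcal R$ where $|y-x^*|=t'$. It is also non-positive where $|x-x_2|=2t$. Hence, for all small $\eps>0$, the function $\Psi=\ell-\eps\psi$ is positive on $\mathcal R$ and satisfies $W\le\Psi$ on $\partial\mathcal R$. At the interior point $(x_1,x_1^*)$ we have $W=\Psi$. It follows that $W/\Psi$ has a positive maximum at an interior point of $\mathcal R$.

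We apply Lemma \ref{le:twopoint} at this point. The error terms below are uniform on $\mathcal R$. We have $\nabla_x\Psi=e+O(\eps)$ and $\nabla_y\Psi=-e+O(\eps)$, so $(P-Q)^2=O(\eps^2)$. Let $e_1,\dots,e_{n-1},e$ be an orthonormal basis. We can choose the bases in Lemma \ref{le:twopoint} so that
\[
(\xi_n,\eta_n)=(e,-e)+O(\eps),\qquad(\xi_i,\eta_i)=(e_i,e_i)+O(\eps)\quad(i<n).
\]
By \eqref{eq:D2l}, $D^2\ell[\xi_i,\eta_i]=O(\eps^2)$ for every $i$. Both $e$ and $\langle z,e\rangle$ are locally constant along the lines with directions $(e,-e)$ and $(e_i,e_i)$, and so $D^2\vartheta[\xi_i,\eta_i]=O(\eps)$. Therefore the left side of \eqref{eq:twopoint} equals
\[
-\eps F(e,D^2\phi)+O(\eps^2)\le-c_1\eps+O(\eps^2).
\]
For small $\eps$ this is negative, which is a contradiction.

\emph{Step 2: $u$ and $v$ are linear.} By Step 1, $u(x)v(x^*)=\langle x,\nu\rangle^2$ in $H$. For $x,x'\in H$, the inequality $W(x',x^*)\le|x'-x^*|$ then gives
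\[
\frac{u(x')}{u(x)}\le\frac{|x'-x^*|^2}{4\langle x,\nu\rangle^2}=\frac{4\langle x,\nu\rangle\langle x',\nu\rangle+|x'-x|^2}{4\langle x,\nu\rangle^2}.
\]
Thus $f(x)=\log(u(x)/\langle x,\nu\rangle)$ satisfies
\[
f(x')-f(x)\le\frac{|x'-x|^2}{4\langle x,\nu\rangle\langle x',\nu\rangle}.
\]
The right side is symmetric in $x$ and $x'$, so $f$ is differentiable with zero gradient. Hence $u=\alpha\langle x,\nu\rangle$ in $H$ and $v=\alpha^{-1}\langle x,\nu\rangle_-$ in $H^*$, for some $\alpha>0$. Since $uv=0$, we get $v=0$ in $H$ and $u=0$ in $H^*$. If $x\in G$ lies on the mirror, then $W(x,x-t\nu)\le t$ gives $u(x)\le\alpha t/4$ for all small $t>0$. So $u(x)=0$, and likewise $v(x)=0$. \done

The supremum defining $J$ might be approached only as $|x-y|\to0$, where Lemma \ref{le:rigid} says nothing. The second lemma excludes this. For $t>0$, let
\[
\mathcal K(t)=\{(x,y):|z-w|\le t,\ \delta t/2\le\ell\le\delta t\}.
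\]

\begin{lemma}\label{le:diag}
Let $(u,v)$ be an admissible pair in $B(w,2t)$ with $J(2t)\le1$, and let $0<\eps\le1/2$. If $W\le(1-\eps)\ell$ on $\mathcal K(t)$, then $J(\delta t/4)\le(1-\eps/2)^2$.
\end{lemma}
\pf We may assume that $w=0$ and $t=1$. We use Lemma \ref{le:barrier}, with the present $\eps$, on the compact set $\mathcal D=\{|z|\le1,\ s\le\delta\}$. Here $1/2\le1-\eps\le d\le1$. A positive maximum of $W/(g(s)+\tau)$ over $\mathcal D$ can only be attained where $|z|=1$ or $s=\delta$. If $|z|=1$, then $W\le\ell=(1-\eps)s$. If $s=\delta$, then $(x,y)\in\mathcal K(1)$, so that $W\le(1-\eps)\ell\le(1-\eps)s$. Using \eqref{eq:g} and letting $\tau\to0$, we obtain
\[
W\le\frac{1-\eps}{1-\eps/4}\,s\qquad\text{in }\mathcal D.
\]
If $x,y\in B(0,\delta/4)$, then $s\le\ell/(1-\eps/4)\le\delta$. Hence $W\le(1-\eps)(1-\eps/4)^{-2}\ell\le(1-\eps/2)\ell$. \done

\pfof{Theorem \ref{th:mono}}
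(a) The inequality $\Pi(r)\le J(r)$ holds because $|x-y|<2r$ in $B_r$. Theorem \ref{th:main} with $a=b=2$ gives $J(r)\le4C_0^2\,\Pi(2r)$, and Lemma \ref{le:local} gives $\Phi(r/2)^{1/p}\le c\,\Pi(r)$.

It remains to prove that $\Pi(2r)\le c\,\Phi(4r)^{1/p}$. Scale so that $4r=1$, and let $\|\cdot\|_q$ be the norm in $L^q(B_1)$. By symmetry we may assume that $S=\{v>0\}\cap B_1$ satisfies $|S|\le|B_1|/2$. We may also assume that $|S|>0$, since otherwise $v=0$ in $B_1$. By Lemma \ref{le:local} with $q=p/2$, and the inequalities of H\"older and Poincar\'e,
\[
M_v(1/2)\le c\|v\|_{p/2}\le c|S|^{1/p}\|v\|_p\le c|S|^{1/p}\|\nabla v\|_p.
\]
Let $\bar u$ be the mean of $u$ over $B_1$. As $u=0$ on $S$, we have $\bar u|S|^{1/p}\le\|u-\bar u\|_p\le c\|\nabla u\|_p$. Hence
\[
M_u(1/2)\le c\|u\|_p\le c\big(\bar u+\|\nabla u\|_p\big)\le c|S|^{-1/p}\|\nabla u\|_p.
\]
Multiplying the two estimates gives the claim. The last assertion in (a) is trivial if $r\geq t/16$. For $r<t/16$ it follows from the preceding inequalities and the monotonicity of $J$.

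(b) Suppose that $J\equiv1$ on $(0,R)$, and let $0<t<R/4$. The upper semicontinuous function $W/\ell$ attains its maximum on $\mathcal K(t)$. By Lemma \ref{le:diag}, this maximum is $1$. By Lemma \ref{le:rigid}, $(u,v)$ is a two-plane pair in $B(w,R-2t)$, and its hyperplane passes within distance $t$ of $w$. Now let $t\to0$. The converse is clear. \done

\pfof{Theorem \ref{th:stab}}
We may assume that $w=0$ and $r=1$. If the theorem is false, then for some $\eps>0$ there are admissible pairs $(u_k,v_k)$ in $B(0,k)$ which satisfy the hypothesis with $\sigma=1/k$ but not the conclusion. We multiply the functions by constants so that
\[
J_k(k)=1,\qquad M_{u_k}(1)=M_{v_k}(1).
\]
Then $J_k(t)\to1$ for every $t>0$. By Theorem \ref{th:mono}(a), $\Pi_k(1)\ge c^{-1}J_k(1/2)$, so $M_{v_k}(1)$ is bounded away from zero. Since $4u_k(x)M_{v_k}(1)\le(|x|+1)^2$, the functions $u_k$ are locally uniformly bounded. The same is true of $v_k$.

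Let $u$ and $v$ be limits along a common subsequence, as in Lemma \ref{le:compact}. By (ii) of that lemma, $W\le\ell$ in $\R^n\times\R^n$. In particular, $(u,v)$ is admissible. Fix $t>0$. Since $J_k(\delta t/4)\to1$, Lemma \ref{le:diag} shows that $\max_{\mathcal K(t)}W_k/\ell\to1$. By (i) of Lemma \ref{le:compact}, $W=\ell$ at some point of $\mathcal K(t)$. Lemma \ref{le:rigid} now shows that $(u,v)$ is a two-plane pair in $\R^n$ with $\alpha\beta=1$. Its hyperplane passes within distance $t$ of the origin for every $t>0$, and hence through the origin.

By (i) and (ii), $M_{u_k}(1)\to\alpha$ and $M_{v_k}(1)\to\beta$. Thus $\Pi_k(1)\to1$. By (iii), the left side of \eqref{eq:close} tends to zero. So the conclusion holds for large $k$, which is a contradiction. \done

\section{Estimates of $p$-harmonic measures and Phragm\'en-Lindel\"of theorems}\label{sec:PL}

In this section $p\in(1,\infty)$. We begin with Beurling's inequality for $p$-harmonic measure, and then turn to growth at infinity.

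\begin{theorem}\label{th:measure}
Let $G_1,G_2\subset B(w,R)$ be disjoint domains, and let $\omega_i$ be the $p$-harmonic measure of $\partial G_i\cap\partial B(w,R)$ with respect to $G_i$. If $a,b>0$ and $a+b=4$, then
\[
\omega_1(x)^{1/a}\,\omega_2(y)^{1/b}\le C_0\,\frac{|x-y|}R
\]
whenever $x\in G_1\cap B(w,R/2)$ and $y\in G_2\cap B(w,R/2)$. In particular,
\[
\omega_1(x)\,\omega_2(y)\le C_0^2\,\frac{|x-y|^2}{R^2}.
\]
\end{theorem}

\begin{remark}
If $G_1$ and $G_2$ are the upper and lower halves of $B(0,R)$, then $\omega_i(x)\ge|x_n|/R$ by comparison. So the last estimate is sharp up to the constant.
\end{remark}

\pfof{Theorem \ref{th:measure}}
Fix $R'<R$ with $x,y\in B(w,R'/2)$. Choose a Lipschitz function $0\le\phi\le1$ with $\phi=0$ in $B(w,R')$ and $\phi=1$ on $\partial B(w,R)$. Let $h_i$ be the $p$-harmonic function in $G_i$ with $h_i-\phi\in W^{1,p}_0(G_i)$. It is the Perron solution for $\phi$, see \cite[Corollary 9.29]{HKM}, and so $\omega_i\le h_i$.

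Exhaust $G_i$ by polyhedra $D_{ij}\Subset G_i$, $j=1,2,\dots$. Let $h_{ij}\in C(\overline{D_{ij}})$ be $p$-harmonic in $D_{ij}$ with boundary values $\phi$. Then $0\le h_{ij}\le1$, and the zero extensions of $h_{1j}$ and $h_{2j}$ form an admissible pair in $B(w,R')$. By Theorem \ref{th:main},
\[
h_{1j}(x)^{1/a}h_{2j}(y)^{1/b}\le C_0|x-y|/R'.
\]
The functions $h_{ij}-\phi$, taken to be zero outside $D_{ij}$, are bounded in $W_0^{1,p}(G_i)$. Hence a subsequence of $h_{ij}$ converges locally uniformly to a $p$-harmonic function with Sobolev boundary values $\phi$, that is, to $h_i$. Let $j\to\infty$ and then $R'\to R$. \done

There is a second notion of $p$-harmonic measure, studied by Bennewitz--Lewis \cite{BL05}. It is the Riesz measure $\mu_u=\Delta_pu$ of a positive solution extended by zero. The next result applies to that notion. For $p=2$ it is the form of Beurling's inequality used in \cite{KPT09}.

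\begin{corollary}\label{cor:riesz}
Let $(u,v)$ be a bounded admissible pair in $B(w,R)$. If $x\in B(w,R/2)$ and $r\le R/8$, then
\[
\mu_u(B(x,r))\,\mu_v(B(x,r))\le c\,r^{2(n-1)}\,\Pi(R)^{p-1}.
\]
Consequently, $\mu_u$ and $\mu_v$ are mutually singular on every Borel subset of $B(w,R)$ of zero $(n-1)$-dimensional Hausdorff measure.
\end{corollary}
\pf Testing with a cut-off function and using Lemma \ref{le:local}, we get
\[
\mu_u(B(x,r))\le c\,r^{n-p}\Big(\sup_{B(x,4r)}u\Big)^{p-1},
\]
and similarly for $v$. The estimate now follows from Theorem \ref{th:mono}(a) in $B(x,R/2)$. Let $\mu$ be the largest measure below both $\mu_u$ and $\mu_v$. Applying the estimate in subballs, we see that locally $\mu(B(x,r))\le Cr^{n-1}$. So $\mu$ vanishes on sets of zero $(n-1)$-dimensional Hausdorff measure. \done

The classical theorem of Phragm\'en and Lindel\"of says, in its sharp form, that if $u$ is subharmonic in the upper half-plane with non-positive boundary values, then $M_{u_+}(R)/R$ has a limit $L\in[0,\infty]$ and $u(x)\le Lx_2$. We now give a version for two arbitrary disjoint open sets.

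\begin{theorem}\label{th:PL}
Let $\Omega_1,\Omega_2\subset\R^n$ be disjoint open sets and let $w\in\R^n$. For $i=1,2$, let $u_i$ be $p$-subharmonic in $\Omega_i$ with
\begin{align}\label{eq:bv}
\limsup_{x\to y}u_i(x)\le0\quad\text{for all }y\in\partial\Omega_i,
\end{align}
and put $M_i(R)=\sup_{\Omega_i\cap B(w,R)}u_i$. Then either one of $u_1,u_2$ is non-positive throughout its domain, or all of the following hold.
\begin{itemize}
\item[(a)] The limit $L=\lim_{R\to\infty}M_1(R)M_2(R)/R^2$ exists in $(0,\infty]$, and
\[
u_1(x)_+\,u_2(y)_+\le\frac L4\,|x-y|^2\qquad\text{for }x\in\Omega_1,\ y\in\Omega_2.
\]
\item[(b)] Equality holds in (a) for some pair $x,y$ if and only if $\Omega_1$ and $\Omega_2$ are complementary half-spaces and each $u_i$ is a multiple of the distance to the boundary.
\item[(c)] If $L<\infty$, then $\mathcal E(R)\to0$ as $R\to\infty$.
\item[(d)] $\displaystyle\liminf_{R\to\infty}\frac{\sqrt{(\log M_1(R))_+}+\sqrt{(\log M_2(R))_+}}{\sqrt{\log R}}\ge2$.
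\end{itemize}
\end{theorem}

\begin{remark}
Taking for $u_2$ a linear function in a half-space, we recover the case $m=n-1$ of the Phragm\'en-Lindel\"of theorem in \cite{Lu16} for finite $p$. Taking for $u_2$ a congruent copy of $u_1$, we see that the same linear growth holds in every domain which is disjoint from a congruent copy of itself. Part (a) also shows that if $u$ is continuous and $p$-subharmonic in $\R^n$ and $\liminf_{R\to\infty}M_{u_+}(R)/R=0$, then every set $\{u>t\}$ is connected. The function $|x_n|$ shows that this growth condition is sharp.
\end{remark}

\pfof{Theorem \ref{th:PL}}
Suppose that both functions are positive somewhere. Let $u$ and $v$ be the zero extensions of their positive parts. Then $(u,v)$ is an admissible pair in $\R^n$, and $\Pi(R)=M_1(R)M_2(R)/R^2$ for large $R$. Let $J_\infty=\lim_{R\to\infty}J(R)\in(0,\infty]$. By the definition of $J$, we have $4u(x)v(y)\le J_\infty|x-y|^2$ for $x\neq y$.

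If $J_\infty=\infty$, then $\Pi(R)\ge c^{-1}J(R/2)\to\infty$, by Theorem \ref{th:mono}(a). If $J_\infty<\infty$, then $J(\sigma R)/J(R/\sigma)\to1$ for each fixed $\sigma$. Thus, for every $\eps>0$, Theorem \ref{th:stab} applies at all large radii $R$. It gives $(1-\eps)J(R)\le\Pi(R)\le J(R)$ and, by \eqref{eq:flat}, $\mathcal E(R)\le c\sqrt\eps$. Hence $L=J_\infty$ in both cases, and (a) and (c) follow.

If equality holds in (a), then $L<\infty$, and Lemma \ref{le:rigid} with $G=\R^n$ shows that $(u,v)$ is a two-plane pair. The disjoint open sets $\Omega_1$ and $\Omega_2$ then contain the two half-spaces, and so they coincide with them. The converse is clear, and this proves (b).

Finally, fix $x,y$ with $u(x)v(y)>0$. Applying Corollary \ref{cor:sqrt} to $u/M_1(R)$ and $v/M_2(R)$ and letting $R\to\infty$, we obtain (d). \done

We end by showing that with three domains the average growth is faster than linear.

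\begin{corollary}\label{cor:three}
There is $\gamma=\gamma(n,p)>0$ with the following property. Let $\Omega_1,\Omega_2,\Omega_3$ be pairwise disjoint open sets. Let $u_i$ be $p$-subharmonic in $\Omega_i$, positive somewhere, and satisfy \eqref{eq:bv}. Then
\[
\liminf_{R\to\infty}\frac{M_1(R)M_2(R)M_3(R)}{R^{3+\gamma}}>0.
\]
\end{corollary}
\pf For every $t>0$, at least one of the three pairs $(\Omega_i,\Omega_j)$ has $\mathcal E(t)\ge1/6$. Otherwise each $\Omega_i$ would fill more than a third of $B_t$. Fix $r$ so large that all $M_i(r)$ are positive. Apply Corollary \ref{cor:gain}, with $\eps_0=1/6$, to the three pairs, and multiply the resulting inequalities. The three numbers $N_{1/6}(r,R)$ add up to at least $\log(R/r)$, and the product of the three functions $\Pi(R)$ is $(M_1(R)M_2(R)M_3(R)/R^3)^2$. The corollary follows, with half the exponent given by Corollary \ref{cor:gain}. \done

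\end{document}
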